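\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\supp}{supp}

\title{The effective Oppenheim problem on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the effective Oppenheim conjecture with the optimal exponent $d-2$ for almost every form on any nondegenerate analytic manifold, of dimension at least two, of indefinite quadratic forms in $d$ variables (under one further generic condition when $d=4$). We obtain similar results for forms of higher degree and for prime variables, with an application to logarithm laws.
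\end{abstract}

\maketitle

\section{Introduction}
Let $Q$ be an indefinite quadratic form in $d\geq3$ variables. It maps the roughly $T^d$ integer vectors of norm at most $T$ into an interval of length about $T^2$, so one expects its values to come within $T^{-(d-2)+\epsilon}$ of any given number. Ghosh and Kelmer \cite{GK} confirmed this for the target $0$ and almost every ternary form, by solving a shrinking target problem for the action of $\SO(2,1)$ on the space of lattices. Their argument averages over the whole space of forms and gives no information on a proper submanifold. We show that two parameters are enough to reach the optimal exponent, however large $d$ is. We then treat forms of higher degree, and return to the space of lattices to study cusp excursions of orbits that start on a submanifold.

\subsection{Quadratic forms}
Let $\cQ_d$ be the manifold of real indefinite quadratic forms in $d\geq3$ variables of determinant $\pm1$. A connected real analytic submanifold $M\subseteq\cQ_d$ is \emph{nondegenerate} if it lies in no proper linear subspace of the space of quadratic forms. This is the analogue of the condition used by Kleinbock and Margulis \cite{KM} in linear Diophantine approximation. Two forms make a \emph{nonsingular pair} if their gradients are linearly independent at every common zero in $\C^d\setminus\{0\}$. For $Q,Q'\in\cQ_d$ this holds when the polynomial $\det(xQ+Q')$ has distinct roots.

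We fix a norm on $\R^d$, and ``almost every'' always refers to Lebesgue measure in local coordinates. The notation $A\ll B$ means that $|A|\leq CB$ for a constant $C$, and $A\asymp B$ means $A\ll B\ll A$.

\begin{thm}\label{t:quad}
Let $M\subseteq\cQ_d$ be a connected real analytic submanifold of dimension at least two. If $d\geq4$ assume that $M$ is nondegenerate, and if $d=4$ assume also that it contains a nonsingular pair. Fix $\xi\in\R$ and $0\leq\tau<d-2$. Then for almost every $Q\in M$ and all sufficiently large $T$ there is a primitive $n\in\Z^d$ with
$$\|n\|\leq T\quad\text{and}\quad 0<|Q(n)-\xi|<T^{-\tau}.$$
Moreover, the number of such $n$ is $\gg_Q T^{d-2-\tau}$.
\end{thm}

In particular, the conclusion of Ghosh and Kelmer holds on every analytic surface of ternary forms, with no further hypothesis.

\begin{rem}
For the full space of forms the optimal exponent is known in all dimensions; see \cite{GK,GK2,GGN,AM,KY}. These proofs use the invariant measure on the space of lattices. The study of smaller families was begun by Bourgain \cite{B}, who considered $x^2+\alpha y^2-\beta z^2$. He obtained every $\tau<1$ for almost every pair $(\alpha,\beta)$. For fixed $\alpha$ and almost every $\beta$ he obtained $\tau<2/5$, and $\tau<1$ under the Lindel\"of hypothesis. His method rests on Dirichlet polynomials, and was extended to other diagonal ternary problems by Schindler \cite{S} and by Ghosh and Kumaraswamy \cite{GKu}. The deep theorems of \cite{BGHM,LMWY} apply to individual Diophantine forms, but their exponents fall short of $d-2$. We know of no earlier result that gives the optimal exponent on a general class of proper submanifolds.
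\end{rem}

\begin{rem}
The exponent cannot be improved. Suppose that at a point of $M$ some directional derivative of $Q$ has no nontrivial real zero in common with $Q$. Near this point the condition $|Q(n)-\xi|<\|n\|^{-\tau}$ cuts out a set of measure $O(\|n\|^{-2-\tau})$, so for $\tau>d-2$ there are almost surely only finitely many solutions. Nor can nondegeneracy simply be dropped. If $Q_0,Q_1,Q_2$ are integral forms, then for almost every $(s,t)$ the nonzero values of $Q_0+sQ_1+tQ_2$ at $n$ have size $\gg\|n\|^{-4-\epsilon}$, by the Borel--Cantelli lemma. The conclusion therefore fails for such families once $d\geq7$.
\end{rem}

\begin{rem}
Our method does not treat curves, and in particular it does not remove the Lindel\"of hypothesis from Bourgain's one-parameter theorem. We also do not know whether the extra hypothesis for $d=4$ is needed.
\end{rem}

\subsection{Forms of higher degree}
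Theorem \ref{t:quad} is a special case of a result that uses no symmetry of the forms. Let $2\leq k<d$, let $U\subseteq\R^m$ be open and connected, and let $s\mapsto F_s$ be a real analytic map from $U$ to the space of real forms of degree $k$ in $d$ variables. We call the family \emph{admissible} if
\begin{itemize}
\item[(P)] for some $s$, the form $F_s$ and two of its first partial derivatives with respect to $s$ are linearly independent,
\end{itemize}
and at least one of the following holds:
\begin{itemize}
\item[(i)] $k=2$, $d=3$, and some $F_s$ is nonsingular;
\item[(ii)] $k=2$, $d\geq5$, some $F_s$ is nonsingular, and the $F_s$ span the space of all quadratic forms;
\item[(iii)] $d\geq4$, and the family contains $d$ algebraically independent forms as well as a nonsingular pair.
\end{itemize}

\begin{thm}\label{t:main}
Let $\{F_s\}$ be admissible, and fix $\xi\in\R$ and $0\leq\tau<d-k$. For almost every $s$ such that $F_s$ has a nonsingular real zero, and for all sufficiently large $T$,
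$$\#\{n\in\Z^d\text{ primitive}:\ \|n\|\leq T,\ 0<|F_s(n)-\xi|<T^{-\tau}\}\gg_s T^{d-k-\tau}.$$
If $|n_1|,\dots,|n_d|$ are all required to be prime, the same holds with the right hand side divided by $(\log T)^d$.
\end{thm}

\begin{cor}\label{c:diag}
The conclusions of Theorem \ref{t:main} hold for $F_s=\sum_{i=1}^d a_i(s)x_i^k$ whenever the analytic functions $a_i$ are linearly independent and \textup{(P)} holds. For example, they hold for almost every $s,t>0$ for
$$x_1^k+sx_2^k+s^2x_3^k+\dots+s^{d-2}x_{d-1}^k-tx_d^k.$$
\end{cor}

\subsection{Logarithm laws}
Let $Q_0=\sum\pm x_i^2$ be indefinite, with first sign positive and last sign negative. Put $H=\SO(Q_0)$, and let $H_T$ be the set of elements of $H$ of matrix norm at most $T$. For a lattice $\Lambda$ let $\alpha_1(\Lambda)$ be the reciprocal of the length of its shortest nonzero vector.

\begin{cor}\label{c:log}
Let $s\mapsto g_s\in\SL_d(\R)$ be analytic, and assume that the forms $v\mapsto Q_0(vg_s)$ make up an admissible family. Then for almost every $s$,
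$$\liminf_{T\to\infty}\frac{\log\sup_{h\in H_T}\alpha_1(\Z^dg_sh)}{\log T}\geq\frac{d-2}{d}.$$
\end{cor}

For $d=3$ this is the rate found in \cite{GK} for Haar almost every lattice.

\subsection{Plane curves}
When there are two parameters, each integer vector $n$ determines a plane curve, namely the set of $s$ with $F_s(n)=\xi$. We have about $T^d$ curves, and we must show that almost every point lies within $T^{-d+\epsilon}$ of one of them. A second moment argument would require counting the pairs of curves that are nearly tangent, which is a Diophantine problem of the same kind as the one we started with. We avoid it by using the following theorem of Zahl \cite[\S1.4]{Z}. For a function $g$ on an interval $I$ write $g^r=\{(t,y)\in I\times\R:|y-g(t)|<r\}$.

\begin{thm}[Zahl]\label{t:Zahl}
Let $\ell\geq1$, $p=(\ell+1)/\ell$, and let $I$ be a compact interval. Let $\cF\subset C^\infty(I)$ satisfy $\sup_{g\in\cF}\|g^{(i)}\|_\infty<\infty$ for every $i\geq0$, and suppose that for some $c>0$
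\begin{equation}\label{e:tang}
\inf_{t\in I}\sum_{i=0}^{\ell}|g^{(i)}(t)-\tilde g^{(i)}(t)|\geq c\|g-\tilde g\|_{C^\ell(I)}\qquad(g,\tilde g\in\cF).
\end{equation}
Let $\epsilon>0$, and let $r>0$ be sufficiently small in terms of $\cF$ and $\epsilon$. If $\cF'\subseteq\cF$ has at most $\rho/r$ elements in every ball of radius $\rho\geq r$ in $C^\ell(I)$, then
\begin{equation}\label{e:Zahl}
\Big\|\sum_{g\in\cF'}\one_{g^r}\Big\|_p\leq r^{-\epsilon}(r\,\#\cF')^{1/p}.
\end{equation}
\end{thm}

The proof of Theorem \ref{t:main} has three steps. An algebraic argument shows that in an admissible family our curves cannot be tangent to high order. The spacing of rational points then allows us to apply Theorem \ref{t:Zahl}. Finally, we turn this upper bound into a lower bound for the number of curves near a typical point, by separating high and low frequencies.

\begin{rem}
Treating a set of points as a family of curves is the idea behind the restricted projection theorem of K\"aenm\"aki, Orponen and Venieri \cite{KOV}. The frequency decomposition is a version of the high--low method of Guth, Solomon and Wang \cite{GSW}; see also \cite{GGW}. Restricted projection theorems enter the Oppenheim problem in a different way in \cite{LMWY}, where they increase the dimension of a piece of an orbit.
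\end{rem}

\section{Proofs}
Until \S\ref{s:thms} we work with an admissible family with $m=2$. We write $s=(t,y)$ and $f(s,v)=F_s(v)$, and $\nabla$ denotes the gradient in $v$.

\subsection{Curvature}
The vector field $X=f_y\partial_t-f_t\partial_y$ is tangent to the level curves of $f(\cdot,v)$. Put
$$W(s,v)=\nabla f\wedge X\nabla f\wedge\dots\wedge X^{d-2}\nabla f.$$
Its coordinates are homogeneous polynomials in $v$ with coefficients analytic in $s$. Suppose that $f(s,v)=0$ and $f_y(s,v)\neq0$. Near $s$ the zero set of $f(\cdot,v)$ is a graph $y=g(t,v)$, along which $X=f_y\,d/dt$. By Euler's identity the curve
\begin{equation}\label{e:curve}
t\mapsto\nabla f(t,g(t,v),v)
\end{equation}
lies in the hyperplane annihilated by $v$. Thus $W(s,v)\neq0$ exactly when the Wronskian of \eqref{e:curve}, viewed as a curve in this hyperplane, is nonzero at $s$.

\begin{prop}\label{p:curv}
For almost every $s$ such that $F_s$ has a nonsingular real zero, there is $v\in\R^d$ with $f(s,v)=0$ and $W(s,v)\neq0$. One can choose $v$ outside any given finite union of hyperplanes.
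\end{prop}

\begin{proof}
Extend the family holomorphically to a connected neighborhood of $U$ in $\C^2$. We say that a property holds for generic $s$ if it holds outside a proper analytic subset of this neighborhood. It then holds for almost every $s\in U$.

For generic $s$ the form $F_s$ is irreducible over $\C$. This is clear in cases (i) and (ii). In case (iii), $F_s$ makes a nonsingular pair with a fixed member $F'$ for generic $s$. If $F_s=GG'$, then $G,G',F'$ have a nontrivial common zero because $d\geq4$, and $\nabla F_s$ vanishes there, a contradiction.

If an irreducible form has a nonsingular real zero, its real zeros are Zariski dense among its complex zeros. It is therefore enough to show that for generic $s$ the form $F_s$ does not divide all the coordinates of $W(s,\cdot)$. Divisibility by a nonzero $F_s$ amounts to the vanishing of certain minors, which are holomorphic in $s$. So we assume, seeking a contradiction, that for complex $s$ and $v$
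\begin{equation}\label{e:W0}
W(s,v)=0\quad\text{whenever $F_s\neq0$ and $f(s,v)=0$.}
\end{equation}

Let $\cV$ be the complex span of the family. In cases (ii) and (iii) fix $d$ forms in $\cV$ whose Jacobian determinant $J$ is a nonzero polynomial. Fix a generic $s_0=(t_0,y_0)$ and write $F_0=F_{s_0}$. Then $F_0$ is irreducible, and the forms $F_0$, $f_t(s_0,\cdot)$, $f_y(s_0,\cdot)$ are linearly independent. In cases (i) and (ii) $F_0$ is nonsingular. In cases (ii) and (iii) it does not divide $J$, since $J$ has finitely many irreducible factors. In case (iii) it makes a nonsingular pair with $F_s$ for generic $s$.

\medskip\noindent\emph{Step 1: a fibration.}
Let $Y\subset\PP^{d-1}(\C)$ be the hypersurface $F_0=0$, and let $Y^\circ$ be the nonempty Zariski open set of smooth points at which $f_y(s_0,\cdot)\neq0$. For $v\in Y^\circ$ expand
$$g(t,v)=y_0+\sum_{j\geq1}a_j(v)(t-t_0)^j.$$
The $a_j$ are regular functions on $Y^\circ$. The function $a_1=-f_t/f_y$ is not constant, by the linear independence noted above.

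By \eqref{e:W0} the Wronskian of \eqref{e:curve} vanishes identically. The curve therefore lies in a subspace of codimension two in $\C^d$, and is annihilated by some $u\notin\C v$. Taking $t=t_0$ shows that $u$ gives a nonzero tangent vector to $Y$ at $v$. Differentiating $f(t,g(t,v),v)=0$ in the direction $u$ gives $\partial_ug(t,v)=0$ for all $t$, so $da_j(u)=0$ for all $j$. If $d=3$ then $Y^\circ$ is a curve, so $a_1$ is constant, and we have our contradiction.

Let $d\geq4$. Since $Y^\circ\times Y^\circ$ is Noetherian, for $j$ large the map $\pi=(a_1,\dots,a_j)$ has the property that $\pi(v)=\pi(v')$ if and only if $g(\cdot,v)=g(\cdot,v')$. Its differential is nowhere injective, so
$$h=\dim Y-\dim\pi(Y^\circ)\geq1.$$
Every component of every fiber of $\pi$ has dimension at least $h$. In particular, each point of $Y^\circ$ lies on an irreducible projective curve $C\subset Y$ such that $\pi$ is constant on $C\cap Y^\circ$.

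\medskip\noindent\emph{Step 2: divisors made of fibers.}
Choose a small ball $O\subset Y^\circ$ and a disc $\Delta$ around $t_0$ such that $g$ is holomorphic on $\Delta\times O$. As $a_1$ is not constant, $g(t,\cdot)$ is not constant on $O$ for small $t\neq t_0$. Hence there is a nonempty open set $\cS\subset\C^2$ such that, for $s=(t,y)\in\cS$, the set $\{v\in O:g(t,v)=y\}$ is a nonempty analytic hypersurface in $O$. This hypersurface lies in $\{F_s=0\}$, and with each of its points it contains the part in $O$ of the fiber of $\pi$ through that point.

Shrinking $\cS$, we may assume that $F_s\notin\C F_0$, and in case (iii) that $F_0,F_s$ is a nonsingular pair, for all $s\in\cS$. The hypersurface above then contains an open piece of an irreducible component $D_s$ of $Y\cap\{F_s=0\}$. On this piece the fibers of $\pi|_{D_s}$ have dimension at least $h$, so
\begin{equation}\label{e:vertical}
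\dim\pi(D_s\cap Y^\circ)\leq\dim Y-1-h<\dim\pi(Y^\circ).
\end{equation}
We claim that $D_s$ is the zero set on $Y$ of a form $G_s$, where either
\begin{itemize}
\item[(a)] $G_s=F_s$, or
\item[(b)] we are in case (ii), $G_s$ is linear, and $G_s$ divides $F_s$ modulo $F_0$.
\end{itemize}
In case (iii) the set $Y\cap\{F_s=0\}$ is a smooth complete intersection of positive dimension. It is connected \cite[III, Ex.~5.5]{H}, hence irreducible, and (a) holds. In case (ii) the homogeneous coordinate ring of $Y$ is factorial by Klein's theorem \cite[II, Ex.~6.5]{H}, and we take for $G_s$ the appropriate prime factor of $F_s$.

\medskip\noindent\emph{Step 3: the contradiction.}
Choose $s_1,s_2,\ldots\in\cS$ such that any $\dim\cV$ of the forms $F_{s_i}$ span $\cV$. This can be done inductively, since at each stage we need only avoid finitely many proper analytic sets. Write $G_i=G_{s_i}$. There are countably many points $P\in\PP^{d-1}(\C)$ that occur as the unique common zero of a collection of linear forms $G_i$. By \eqref{e:vertical} and Baire's theorem there is $v\in Y^\circ$ such that
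\begin{itemize}
\item $\pi(v)\notin\pi(D_{s_i}\cap Y^\circ)$ for every $i$, and $J(v)\neq0$;
\item in case (ii), $v$ is not orthogonal, with respect to $F_0$, to any of the points $P$.
\end{itemize}
Let $C$ be a curve through $v$ as in Step 1. No $G_i$ vanishes anywhere on $C\cap Y^\circ$. So the divisors of the $G_i$ on the normalization of $C$ are effective, have bounded degree, and are supported on a fixed finite set. After passing to an infinite subsequence, the $G_i$ all have the same degree and the same divisor. They are then proportional on $C$.

If the $G_i$ are of type (a), they span $\cV$, so all the forms in $\cV$ are proportional on $C$. But $J(v)\neq0$, so $d$ of these forms define a rational map of $\PP^{d-1}$ that is a local isomorphism at $v$. Such a map cannot be constant on $C$.

If the $G_i$ are of type (b), let $L$ be their span. Its restriction to $C$ is one dimensional, so $L$ is not the space of all linear forms. On the common kernel of $L$ each $F_{s_i}$ is a multiple of $F_0$, and by (ii) so is every quadratic form. The kernel is therefore one dimensional, and is one of the points $P$. Projection from $P$ is constant on $C$, so $C$ is a line through $v$ and $P$. As this line lies in $Y$, the points $v$ and $P$ are orthogonal, contrary to the choice of $v$.
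\end{proof}

\subsection{Integer points as curves}\label{s:curves}
Fix $s_0=(t_0,y_0)\in U$ and $v_0\in\R^d$ as in Proposition \ref{p:curv}. We take $v_0$ with nonzero coordinates of distinct absolute values, and scale it so that $v_0=(\omega_0,1)$ with $\omega_0\in\R^e$. Here and below
$$e=d-1\geq2,\qquad p=\frac{e}{e-1}\in(1,2].$$
Since $W(s_0,v_0)\neq0$, the derivatives $f_t$ and $f_y$ do not both vanish at $(s_0,v_0)$, and we may assume that $f_y\neq0$. The implicit function theorem gives an analytic function $g(t,\omega,\eta)$, defined near $(t_0,\omega_0,0)$ and equal to $y_0$ there, with
$$f\big(t,g(t,\omega,\eta),(\omega,1)\big)=\eta.$$
Write $g(t,\omega)=g(t,\omega,0)$. The vector $\nabla_\omega g$ is obtained from \eqref{e:curve} by dropping the last coordinate and dividing by $-f_y$, so its Wronskian in $t$ is nonzero at $(t_0,\omega_0)$. That is, the map
$$\Phi_t(\omega)=\big(g,\partial_tg,\dots,\partial_t^{e-1}g\big)(t,\omega)$$
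has invertible derivative at $(t_0,\omega_0)$. We fix a closed interval $I$ centered at $t_0$ and a closed cube $\Omega$ centered at $\omega_0$, small enough that
\begin{equation}\label{e:bilip}
|\Phi_t(\omega)-\Phi_t(\omega')|\asymp|\omega-\omega'|\qquad(t\in I,\ \omega,\omega'\in\Omega).
\end{equation}
We also require that $f_y\neq0$ on the corresponding graphs, and that the coordinates of $(\omega,1)$ are nonzero with distinct absolute values for $\omega\in\Omega$. Implied constants may depend on these data and on $\xi$ and $\tau$.

Let $N$ be a large power of $2$. For $n\in\Z^d$ with $n_d>0$ put $\omega_n=(n_1,\dots,n_e)/n_d$, and let $\cP_N$ be the set of primitive $n$ with $N/2\leq n_d\leq N$ and $\omega_n\in\Omega$. The points $\omega_n$, $n\in\cP_N$, are $N^{-2}$-separated. To $n\in\cP_N$ we attach the function
$$g_n(t)=g(t,\omega_n,\xi n_d^{-k}),\qquad t\in I.$$
The derivatives of the $g_n$ of any given order are uniformly bounded, and
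\begin{equation}\label{e:pert}
\|g_n-g(\cdot,\omega_n)\|_{C^{e-1}(I)}\ll N^{-2}.
\end{equation}
Moreover, when $|y-g_n(t)|$ is small,
\begin{equation}\label{e:value}
|F_{(t,y)}(n)-\xi|\asymp N^k|y-g_n(t)|.
\end{equation}

The scale that we want to reach is $\delta=N^{-k-\tau}$. Put
$$\lambda=d-k-\tau>0,\qquad\gamma=\min(\lambda/d,1/40).$$
Let $K$ be the largest power of $2$ not exceeding $N^\gamma$, let $r_0=K^{-4}$, and let $r_1$ be the largest power of $2$ not exceeding $\delta/K$. The letter $r$ always denotes a power of $2$ with $r_1\leq r\leq r_0$, and we write
$$A=rN^dK^{1-e}.$$
Then $A\geq\frac12N^\lambda K^{-e}\geq1$. The letter $\theta$ denotes a half-open dyadic cube of side $1/K$ that meets $\Omega$, and $\cP_\theta=\{n\in\cP_N:\omega_n\in\theta\}$.

\begin{lem}\label{l:spacing}
A cube of side $\rho\leq1/K$ contains $O(1+A\rho/r)$ of the points $\omega_n$, $n\in\cP_N$.
\end{lem}

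\begin{proof}
The vectors $n$ in question lie in a symmetric convex body $B\subset\R^d$ contained in the $O(\rho N)$-neighborhood of a segment of length $O(N)$. Let $V$ be their span and $j=\dim V$. If $j=1$ there is only one of them. Suppose that $j\geq2$. The lattice $V\cap\Z^d$ has covolume at least $1$, and $B$ contains $j$ independent points of it, so it has a fundamental domain inside $jB\cap V$. The number of lattice points in $B\cap V$ is therefore
$$\ll\operatorname{vol}_j(B\cap V)\ll N(\rho N)^{j-1}\leq\rho N^2+\rho^eN^d.$$
Since $\rho\leq1/K$ and $K\leq N$, both terms are at most $\rho N^dK^{1-e}=A\rho/r$.
\end{proof}

\begin{lem}\label{l:kakeya}
For every $\epsilon>0$, uniformly in $r$ and $\theta$,
$$\Big\|\sum_{n\in\cP_\theta}\one_{g_n^r}\Big\|_p^p\ll_\epsilon N^\epsilon A^{p-1}r\,\#\cP_\theta.$$
\end{lem}

\begin{proof}
By \eqref{e:bilip} and \eqref{e:pert} there is a constant $C_0$ such that, if $|\omega_n-\omega_{n'}|\geq C_0N^{-2}$, then for all $t\in I$
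\begin{equation}\label{e:sep}
\sum_{i=0}^{e-1}|g_n^{(i)}(t)-g_{n'}^{(i)}(t)|\asymp|\omega_n-\omega_{n'}|\asymp\|g_n-g_{n'}\|_{C^{e-1}(I)}.
\end{equation}
List the points $\omega_n\in\theta$ so that the points of each dyadic subcube are consecutive, and deal them out cyclically into $\lceil C_1A\rceil$ classes, where $C_1$ is a large constant. By Lemma \ref{l:spacing}, each class has $O(1+\rho/(C_1r))$ points in any dyadic cube of side $\rho$, and hence in any ball of radius $\rho$. The implied constant is independent of $C_1$. A ball of radius $\max(C_1r,C_0N^{-2})$ thus contains $O(1)$ points of a class, so a greedy coloring splits each class into $O(1)$ subsets that are separated by this distance.

Let $\cF'$ be the family of functions $g_n$ coming from one such subset. By \eqref{e:sep} it satisfies \eqref{e:tang} with $\ell=e-1$ and a fixed $c$. A ball of radius $\rho$ in $C^{e-1}(I)$ contains at most one of its elements if $\rho$ is less than a fixed multiple of $C_1r$, and $O(\rho/(C_1r))$ of them otherwise. For $C_1$ large this is at most $\rho/r$ whenever $\rho\geq r$.

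We claim that for $N$ large \eqref{e:Zahl} holds for all these families. This needs a short argument, since Theorem \ref{t:Zahl} concerns subsets of one fixed set $\cF$. Suppose that it fails for families $\cF'_i$ along a sequence $N_i\to\infty$. Their diameters in $C^{e-1}(I)$ are $O(1/K)$, so we may assume that $\cF_i'$ has diameter at most $2^{-i}/10$. Subtract one member of $\cF_i'$ from all of its members, and then add the constant $2^{-i}$. This is a measure preserving shear of $I\times\R$, and it changes neither side of \eqref{e:Zahl}. Two functions from the new families with indices $i<i'$ differ by a constant of size at least $2^{-i-1}$, plus a function of $C^{e-1}$ norm at most $2^{-i}/5$. The union $\cF$ of the new families therefore satisfies the hypotheses of Theorem \ref{t:Zahl}. Since $r\leq K^{-4}\to0$, this is a contradiction, and the claim follows.

Summing \eqref{e:Zahl} over the $O(A)$ families and applying H\"older's inequality gives
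$$\Big\|\sum_{n\in\cP_\theta}\one_{g_n^r}\Big\|_p\ll r^{-\epsilon}A^{1-1/p}(r\,\#\cP_\theta)^{1/p}.$$
As $r\geq N^{-d}$ and $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Counting the curves near a point}
For a function $\kappa$ on $\R$ and $\rho>0$ put $\kappa_\rho(u)=\rho^{-1}\kappa(u/\rho)$. Given weights $0\leq w_n\ll1$, define
$$M[\kappa](t,y)=N^{-d}\sum_{n\in\cP_N}w_n\,\kappa(y-g_n(t)).$$
Fix a real Schwartz function $\phi$ such that $\hat\phi$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\psi=\phi-\phi_2$. Then $\hat\psi$ is supported where $1/2\leq|\nu|\leq2$, and
\begin{equation}\label{e:tele}
\phi_{r_1}=\phi_{r_0}+\sum_{r_1\leq r<r_0}\psi_r.
\end{equation}
Let $I_0$ be the middle half of $I$, and let $R=I_0\times[y_0-1,y_0+1]$. We first show that the high frequencies contribute little.

\begin{prop}\label{p:high}
For every $\epsilon>0$, uniformly in $r$,
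$$\|M[\psi_r]\|_{L^1(R)}\ll_\epsilon N^\epsilon K^{-1/e}.$$
\end{prop}

\begin{proof}
Take a smooth partition of unity $\chi_a(t)=\chi(Kt-a)$, $a\in\Z$, with $\chi$ supported in $[-1,1]$. We only use the $O(K)$ values of $a$ for which $\supp\chi_a$ meets $I_0$. For each $\theta$ pick $\omega_\theta\in\theta\cap\Omega$, and let $j(a,\theta)$ be an integer nearest to $K\partial_tg(a/K,\omega_\theta)$. There is a constant $C\geq1$ such that for $n\in\cP_\theta$ and $t\in\supp\chi_a$,
\begin{equation}\label{e:slope}
|g_n(t)-g(t,\omega_\theta)|\leq C/K,\qquad|Kg_n'(t)-j(a,\theta)|\leq C.
\end{equation}
On $R$ we have $M[\psi_r]=\sum_{a,j}h_{a,j}$, where
$$h_{a,j}(t,y)=N^{-d}\sum_{\theta:\,j(a,\theta)=j}\ \sum_{n\in\cP_\theta}w_n\,\chi_a(t)\psi_r(y-g_n(t)).$$

\medskip\noindent\emph{Step 1: curves with different slopes are almost orthogonal.}
Fix $\beta_1\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on $\supp\hat\psi$, and $\beta_2\in C_c^\infty(\R)$ equal to $1$ on $[-2C,2C]$. Let $S_j$ be the Fourier multiplier on $\R^2$ with symbol
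$$m_j(\sigma,\nu)=\beta_1(r\nu)\,\beta_2(K\sigma/\nu+j).$$
In the linear coordinates $r\nu$ and $r(K\sigma+j\nu)$ the symbol is a fixed smooth function of compact support. Hence the $S_j$ are uniformly bounded on $L^1$. The supports of the $m_j$ have bounded overlap. So the inequality
\begin{equation}\label{e:orth}
\Big\|\sum_jS_jh_j\Big\|_q\ll\Big(\sum_j\|h_j\|_q^q\Big)^{1/q}
\end{equation}
holds for arbitrary functions $h_j$ when $q=1$ and when $q=2$, and by interpolation when $q=p$.

Let $n$ occur in $h_{a,j}$. The Fourier transform of $\chi_a(t)\psi_r(y-g_n(t))$ is
$$\hat\psi(r\nu)\int\chi_a(t)\exp\big(-2\pi i(\sigma t+\nu g_n(t))\big)\,dt.$$
Suppose that $\hat\psi(r\nu)\neq0$ and $m_j(\sigma,\nu)\neq1$. Then $|\nu|\asymp1/r$, and $u=K\sigma/\nu+j$ satisfies $|u|>2C$. Substitute $t=(a+x)/K$. By \eqref{e:slope}, the first derivative in $x$ of $\sigma t+\nu g_n(t)$ has size at least $|\nu u|/(2K^2)$, while the higher derivatives are $O(|\nu|/K^2)$. Since $K^2\leq r^{-1/2}$, four integrations by parts bound the integral by $O(r^2|u|^{-4})$. Now $d\sigma\,d\nu=K^{-1}|\nu|\,du\,d\nu$, so Plancherel's theorem gives
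$$\big\|(1-S_j)\big[\chi_a(t)\psi_r(y-g_n(t))\big]\big\|_2\ll r.$$
Summing over $n$ and $a$, we get $\sum_{a,j}\|(1-S_j)h_{a,j}\|_2\ll Kr\leq K^{-3}$.

The function $\sum_jh_{a,j}$ is supported in a strip that meets $R$ in a set of measure $O(1/K)$. We apply H\"older's inequality on this set, then \eqref{e:orth}, and then H\"older's inequality in $a$. This gives
\begin{align}
\|M[\psi_r]\|_{L^1(R)}&\ll\sum_aK^{-(1-1/p)}\Big\|\sum_jS_jh_{a,j}\Big\|_p+K^{-3}\notag\\
&\ll\Big(\sum_{a,j}\|h_{a,j}\|_p^p\Big)^{1/p}+K^{-3}.\label{e:step1}
\end{align}

\medskip\noindent\emph{Step 2: few curves share a slope.}
Put
$$E_\theta=\frac1{rN^d}\sum_{n\in\cP_\theta}\one_{g_n^r},\qquad E_{a,j}(t,y)=\one_{\supp\chi_a}(t)\sum_{\theta:\,j(a,\theta)=j}E_\theta(t,y).$$
As $\psi$ is a Schwartz function, $|h_{a,j}(t,y)|\ll\sum_{i\in\Z}(1+|i|)^{-2}E_{a,j}(t,y-ir)$. Hence $\|h_{a,j}\|_p\ll\|E_{a,j}\|_p$.

If $\theta$ contributes to $E_{a,j}$ at $(t,y)$, then the first two coordinates of $\Phi_t(\omega_\theta)$ are within $O(1/K)$ of $(y,j/K)$. By \eqref{e:bilip} there are $O(K^{e-2})$ such cubes. H\"older's inequality and Lemma \ref{l:kakeya} now give
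\begin{align*}
\sum_{a,j}\|E_{a,j}\|_p^p&\ll K^{(e-2)(p-1)}\sum_\theta\|E_\theta\|_p^p\\
&\ll_\epsilon N^\epsilon K^{(e-2)(p-1)}(rN^d)^{-p}A^{p-1}rN^d=N^\epsilon K^{-(p-1)}.
\end{align*}
Since $(p-1)/p=1/e$, the proposition follows from \eqref{e:step1}.
\end{proof}

For the low frequencies we specify the weights. Write $\omega(v)=(v_1,\dots,v_e)/v_d$. Fix a nonnegative $w\in C_c^\infty(\R^d)$ that is positive at $\frac34v_0$, and is supported where $1/2<v_d<1$ and $\omega(v)$ is interior to $\Omega$. In the \emph{primitive case} we take $w_n=w(n/N)$ and $L=1$. In the \emph{prime case} we take $L=(\log N)^d$ and
$$w_n=w(n/N)\prod_{i=1}^d\frac{\log|n_i|}{\log N}$$
if every $|n_i|$ is prime, with $w_n=0$ otherwise. By the choice of $\Omega$, such prime vectors are automatically primitive when $w(n/N)\neq0$.

\begin{lem}\label{l:low}
In both cases there are a neighborhood $R_0$ of $s_0$ and $c_0>0$ such that $M[\phi_{r_0}]\geq c_0/L$ on $R_0$ for all large $N$.
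\end{lem}

\begin{proof}
For $t\in I$ the map $v\mapsto g(t,\omega(v))$ is a submersion on $\supp w$. It pushes $w(v)\,dv$ forward to a density $\Theta(t,y)$ that is smooth, is compactly supported in $y$, and is positive at $s_0$. Fix $(t,y)$ and put
$$\Psi(v)=w(v)\,\phi_{r_0}\big(y-g(t,\omega(v))\big).$$
Then $\int\Psi=\Theta(t,y)+O(r_0)$ and $\int|\Psi|\ll1$, while $\Psi$ and its gradient are $O(K^8)$. By \eqref{e:pert}, replacing $g_n(t)$ by $g(t,\omega_n)$ changes $M[\phi_{r_0}]$ by $O(K^8N^{-2})$.

In the primitive case, M\"obius inversion and comparison with an integral give
$$\sum_{n\text{ primitive}}\Psi(n/N)=\sum_{b\ll N}\mu(b)\Big((N/b)^d\int\Psi+O\big(K^8(N/b)^{d-1}\big)\Big).$$
Since $d\geq3$ and $K^8=o(N)$, it follows that $M[\phi_{r_0}]=\Theta/\zeta(d)+o(1)$ uniformly.

In the prime case, cut the range of $n$ into cubes of side $NK^{-9}\geq N^{3/4}$. On each cube $\Psi(n/N)$ varies by $O(1/K)$. By the prime number theorem in short intervals \cite{Hux}, the sum of $\prod\log|n_i|$ over the prime vectors in a cube is $1+o(1)$ times its volume, uniformly. Hence $M[\phi_{r_0}]=(\Theta+o(1))/L$ uniformly. In both cases the lemma follows because $\Theta(s_0)>0$.
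\end{proof}

\begin{prop}\label{p:local}
The conclusions of Theorem \ref{t:main} hold for almost every $s$ in a neighborhood of $s_0$.
\end{prop}

\begin{proof}
Let $c_1>0$ be small, and let $\kappa\geq0$ be smooth, supported in $[-c_1,c_1]$, and of integral $1$. Let $R_1$ be a compact neighborhood of $s_0$ contained in the interiors of $R$ and $R_0$. Below, $*$ denotes convolution in $y$. We have
$$\|\kappa_\delta-\kappa_\delta*\phi_{r_1}\|_{L^1(\R)}\ll r_1/\delta\leq1/K.$$
Together with \eqref{e:tele} and Proposition \ref{p:high}, this gives
$$\big\|M[\kappa_\delta]-\kappa_\delta*M[\phi_{r_0}]\big\|_{L^1(R_1)}\ll\frac1K+\sum_{r_1\leq r<r_0}\|M[\psi_r]\|_{L^1(R)}\ll N^{-\gamma/(2e)}.$$
By Lemma \ref{l:low}, $\kappa_\delta*M[\phi_{r_0}]\geq c_0/L$ on $R_1$ for large $N$. So the set of $s\in R_1$ with $M[\kappa_\delta](s)<c_0/(2L)$ has measure $O(LN^{-\gamma/(2e)})$. This is summable over the powers of $2$. By the Borel--Cantelli lemma, for almost every $s=(t,y)\in R_1$ and all large $N$,
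$$\#\{n\in\cP_N:\ w_n\neq0,\ |y-g_n(t)|\leq c_1\delta\}\gg\delta N^d/L=N^{d-k-\tau}/L.$$
We may discard the null set of $s$ lying on the graph of some $g_n$. Given a large $T$, choose $N\asymp T$ such that $\|n\|\leq T$ for all $n\in\cP_N$. By \eqref{e:value} the vectors just counted satisfy $0<|F_s(n)-\xi|\ll c_1T^{-\tau}$, with an implied constant independent of $c_1$. Taking $c_1$ small completes the proof.
\end{proof}

\subsection{Diophantine approximation}\label{s:thms}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose first that $m=2$. By Propositions \ref{p:curv} and \ref{p:local}, almost every $s_0$ such that $F_{s_0}$ has a nonsingular real zero has a neighborhood in which the conclusions hold almost everywhere. Countably many of these neighborhoods cover all such $s_0$, which settles this case.

For general $m$, let $B\subseteq U$ be the Borel set of $s$ for which $F_s$ has a nonsingular real zero but the conclusions fail. Fix $s_*\in U$. Admissibility is witnessed by the members of the family at finitely many points, together with two directions $u_1,u_2$ at a point $s'$ where (P) holds. These witnesses can be perturbed: algebraic independence is the nonvanishing of a Jacobian, and all the other conditions are plainly open.

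Since $U$ is connected, polynomial approximation and interpolation provide a polynomial curve $c:[0,1]\to U$ that passes through $s_*$ and the witnessing points, with $c(0)=s'$ and $c'(0)=u_1$. Put $\Sigma(x)=c(x_1)+x_2u_2$ for $x$ in a small connected open neighborhood $V$ of $[0,1]\times\{0\}$. There is $b_0>0$ such that for every $b\in\R^m$ with $|b|<b_0$, the two-parameter family $x\mapsto F_{\Sigma(x)+b}$ is defined and admissible on $V$. Hence $\{x\in V:\Sigma(x)+b\in B\}$ is null for each such $b$. By Fubini's theorem, $B$ meets the ball of radius $b_0$ around $\Sigma(x)$ in a null set for almost every $x$. Choosing such an $x$ with $\Sigma(x)$ close to $s_*$ shows that $B$ is null near $s_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quad}]
Every form in $\cQ_d$ has a nonsingular real zero, so it is enough to check that the family given by a connected chart of $M$ is admissible. The determinant is constant on $M$, so $Q$ is not a tangent vector to $M$ at $Q$. This gives (P). If $d=3$ then (i) holds. If $d\geq4$, then by analyticity the forms in the chart span all quadratic forms, which gives (ii) for $d\geq5$. For $d=4$ the chart contains a nonsingular pair, again by analyticity. The Jacobian determinant of four forms is multilinear and is nonzero for $x_1^2,\dots,x_4^2$, so it is nonzero for some four forms in the chart. Thus (iii) holds.
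\end{proof}

\begin{proof}[Proof of Corollary \ref{c:diag}]
If $d=3$ then $k=2$ and (i) holds. Let $d\geq4$. The span of the family contains $x_1^k,\dots,x_d^k$, so as above the family contains $d$ algebraically independent forms. For generic $s,s'$ all the minors $a_i(s)a_j(s')-a_j(s)a_i(s')$ with $i\neq j$ are nonzero. Any nontrivial common zero of $F_s$ and $F_{s'}$ then has at least two nonzero coordinates, and the two gradients are independent there. Thus (iii) holds.
\end{proof}

\subsection{Logarithm laws}

\begin{proof}[Proof of Corollary \ref{c:log}]
Fix $0<\tau<d-2$, and let $s$ be a point at which Theorem \ref{t:main} holds with $\xi=0$. For every large $N$, the lattice $\Z^dg_s$ contains a vector $v$ with $1\ll\|v\|\ll N$ and $|Q_0(v)|\leq\varepsilon^2$, where $\varepsilon=N^{-\tau/2}$. An orthogonal matrix in $H$ moves $v$ to a vector $(a,0,\dots,0,b)$. One of $|a+b|$ and $|a-b|$ equals $l=|a|+|b|\asymp\|v\|$, and the other is at most $\varepsilon^2/l$. Apply the hyperbolic rotation in the first and last coordinates that divides the former by $l/\varepsilon$ and multiplies the latter by $l/\varepsilon$. We obtain $h\in H$ with
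$$\|h\|\ll N^{1+\tau/2}\quad\text{and}\quad\|vh\|\ll N^{-\tau/2}.$$
Hence $\sup_{h\in H_T}\alpha_1(\Z^dg_sh)\gg T^{\tau/(2+\tau)}$ for all large $T$. Letting $\tau$ tend to $d-2$ along a sequence proves the corollary.
\end{proof}

\end{document}
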